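\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Oc}{{\mathbb O}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\bf\Large A $C^2$ counterexample to the convex Seifert conjecture on brake orbits
\footnotetext{2020 {\it Mathematics Subject Classification}. Primary 37J46; Secondary 53D12, 70H12.
\endgraf
{\it Key words and phrases.} Brake orbit; Seifert conjecture; reversible convex hypersurface; resonance; successive conjugations}}
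\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{12cm}
{\small {\bf Abstract}\quad
The convex form of Seifert's conjecture predicts at least $n$ geometrically distinct brake orbits on a reversible compact convex hypersurface in $\R^{2n}$. Liu and Zhang proved this bound for centrally symmetric $C^2$ hypersurfaces of positive Gaussian curvature. We show that it fails in this class without central symmetry. For every $n\ge 33$ there is a reversible compact convex $C^2$ hypersurface $\Sigma\subset\R^{2n}$ of positive Gaussian curvature such that:
\begin{enumerate}
\item[(i)] $\Sigma$ carries exactly $33$ brake orbits;
\item[(ii)] $\Sigma$ is $C^\infty$ outside one of them;
\item[(iii)] $\Sigma$ is as $C^2$-close as desired to a fixed ellipsoid.
\end{enumerate}}
\end{minipage}
\end{center}

\tableofcontents

\section{Introduction and main results}

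Let
$$
J=\begin{pmatrix}0&-I_n\\ I_n&0\end{pmatrix},\qquad
N=\begin{pmatrix}-I_n&0\\ 0&I_n\end{pmatrix}.
$$
As in \cite{LZ}, let $\mathcal H^c_b(2n)$ be the set of compact convex $C^2$ hypersurfaces $\Sigma\subset\R^{2n}$ which have nonvanishing Gaussian curvature and satisfy $N\Sigma=\Sigma$. This paper concerns the problem
\begin{equation}\label{e:brake}
\dot x=J\,{\bf n}_\Sigma(x),\qquad x(t)\in\Sigma,\qquad x(-t)=Nx(t),\qquad x(t+\tau)=x(t),
\end{equation}
where ${\bf n}_\Sigma$ is the outward unit normal and $\tau>0$ is free. The images of its solutions are the \textsf{brake orbits} of $\Sigma$. Equivalently, they are the characteristics that pass through ${\rm Fix}(N)$ at two different times. An irrational ellipsoid has exactly $n$ of them. We give a negative answer to both of these questions:
\begin{itemize}
\item Does every $\Sigma\in\mathcal H^c_b(2n)$ carry at least $n$ brake orbits?
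\item Does the least number of brake orbits in $\mathcal H^c_b(2n)$ tend to infinity with $n$?
\end{itemize}

The first question is the convex form of a conjecture that Seifert \cite{Se} made in 1948 for mechanical systems; see \cite{KKK,GL1} for its formulation for Reeb flows. Rabinowitz \cite{Ra} found one brake orbit on every reversible star-shaped hypersurface, and the bound $n$ was obtained under pinching conditions in \cite{Sz,ABL}. For $\Sigma\in\mathcal H^c_b(2n)$ with $\Sigma=-\Sigma$, Long, Zhang and Zhu \cite{LZZ} found two brake orbits, and Liu and Zhang \cite{LZ} found $n$. Without central symmetry, for smooth convex hypersurfaces, the case $n=2$ is due to Frauenfelder and Kang \cite{FK}. Very recently Gao and Li \cite{GL1,GL2} proved that there are at least three brake orbits if $n\ge3$, and at least $n$ if all chords are nondegenerate.\\

\noindent\textsf{Notation and conventions}. Smooth means $C^\infty$. Cotangent bundles carry their canonical forms, with signs such that $\langle p,w(q)\rangle$ generates the cotangent lift of the flow of the vector field $w$. We write $\hat\phi$ for the cotangent lift of a diffeomorphism $\phi$. A statement holds \textsf{over} a set if it holds at the points which project to that set.\\

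\noindent{1.1.\; \bf Hypersurfaces with a bounded number of brake orbits.}

\begin{theorem}[\textsf{Counterexample}]\label{th:main}
For every $n\ge33$ there is an $N$-invariant ellipsoid in $\R^{2n}$ each $C^2$-neighborhood of which contains some $\Sigma\in\mathcal H^c_b(2n)$ with the following properties.
\begin{enumerate}
\item[\rm (I)] $\Sigma$ carries exactly $33$ brake orbits.
\item[\rm (II)] $\Sigma$ is smooth outside one of them. The linearized Poincar\'e map of that orbit is an involution.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
The convex Seifert conjecture is false in $\mathcal H^c_b(2n)$ for every $n\ge34$, and no lower bound tending to infinity with $n$ holds in these classes.
\end{corollary}

\begin{remark}
(i) The class $\mathcal H^c_b(2n)$ is the one in which \cite[Theorem~1.1]{LZ} is stated. Hence central symmetry cannot be removed from that theorem.

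(ii) In \cite{GL1,GL2} the count of brake orbits is complete for nondegenerate chords, and the difficulty lies with degenerate even iterates. The second iterate of the orbit in (II) is totally degenerate.
\end{remark}

\noindent{1.2.\; \bf Research methods.}\;
We begin with a resonant ellipsoid whose brake orbits are $32$ isolated ones and a family parametrized by $\R P^{n-33}$. We collapse the whole family onto the double cover of one new orbit, as in a period-doubling bifurcation run backwards. The collapse is an infinite composition of symplectic maps, so it creates no long brake orbits. The problem is to keep the hypersurface $C^2$, because the flow rotates around the family by a fixed irrational angle while the linearized flow along the doubled limit orbit is trivial.

Three observations resolve this. First, only the trajectories issuing from ${\rm Fix}(N)$ have to be controlled. They lie on Lagrangian submanifolds parametrized by a curve in $S^8$, and the Hamiltonian is free elsewhere. Second, in $S^8$ there is room to lengthen that curve so that the same irrational rotation is induced by smaller and smaller reversible vector fields (Proposition~\ref{prop:slow}). Third, the collapse has large distortion only over a region where the dynamics is a translation. There we use maps that commute with the translation, so that the Hamiltonian does not change.

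Perturbing a periodic flow by a commuting one goes back to Katok \cite{Ka}, and taking limits of conjugations to Anosov and Katok \cite{AK}. Collapsing a set by cut-off cotangent lifts is a device of Buhovsky, Humili\`ere and Seyfaddini \cite{BHS1,BHS2}, whose limit maps are only continuous. Our limit orbit plays a role similar to that of the rest point of a Stepanoff flow \cite{Ox}. The proof itself quotes only general position and isotopy extension \cite{Hi}.\\

\noindent{1.3.\; \bf Further questions.}\;
We do not settle the conjecture for $4\le n\le33$, or for hypersurfaces that are $C^\infty$ everywhere. Our examples are not claimed to be of the form kinetic plus potential energy; for Seifert's original mechanical problem see \cite{GGP}.\\

\noindent{1.4.\; \bf Organization of the article.}\;
Section~\ref{sec:pre} reduces the theorem to the construction of a time-periodic Hamiltonian and states the two main tools, Proposition~\ref{prop:slow} and Lemma~\ref{lem:contr}. They are proved in Section~\ref{sec:slow} and Appendix~\ref{app:contr}. The construction is carried out in Section~\ref{sec:main}.

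\section{Preliminaries}\label{sec:pre}

\noindent{2.1.\; \bf The Hopf fibres.}\;
Let $\Oc$ be the octonions and $V=\Oc^2\cong\R^{16}$. For $\zeta=(\zeta_0,\zeta')\in\R\times\Oc$ put
$$
T_\zeta(a,b)=(\zeta_0a+\overline{\zeta'}\,b,\ \zeta'a-\zeta_0b).
$$
This operator is symmetric, is linear in $\zeta$, and satisfies $T_\zeta^2=|\zeta|^2$. Let $B=S^8$ be the unit sphere of $\R\times\Oc$. For $\zeta\in B$ the space $\ell_\zeta={\rm Ker}(T_\zeta-1)$ has dimension $8$, and $\ell_\zeta^\perp=\ell_{-\zeta}$. Distinct $\ell_\zeta$ meet only at $0$. The Hopf map $\mathfrak h:V\setminus\{0\}\to B$, defined by $v\in\ell_{\mathfrak h(v)}$, is a submersion.

Put $o=(1,0)$, $r=T_o$ and $\zeta^*=(\zeta_0,-\zeta')$. Then $rT_\zeta r=T_{\zeta^*}$. For a vector field $Y$ on $B$, let $Y^*$ be its image under $\zeta\mapsto\zeta^*$. On an open subset of $B$ we use the coordinates
$$
(\theta,\nu)\in\R/2\pi\Z\times\R^7\longmapsto(\cos\theta,\sin\theta,\nu)/\sqrt{1+|\nu|^2}.
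$$
In them $o=(0,0)$ and $(\theta,\nu)^*=(-\theta,-\nu)$.\\

\noindent{2.2.\; \bf A resonant ellipsoid and a reduction.}\;
Write $n=w+32$ with $w\ge1$, and $\R^n=\R^w\times V\times V$. Points of $\R^{2n}=T^*\R^n$ are $(q,p)$ with $q=(y,q_V)$ and $p=(p_y,p_V)$. Operators on $V$ act diagonally on $q_V$ and $p_V$, and $r$ acts trivially on $\R^w$. After a unitary change of coordinates we may take
$$
N(q,p)=(rq,-rp).
$$
Let $\iota$ be the involution that changes the sign of $(y,p_y)$.

The space $V$ is the sum of the eight real planes with coordinates $(a_l,b_l)$. Let $H_*=\frac12\sum_k\varpi_k(q_k^2+p_k^2)$, where the frequency $\varpi_k$ is $1/2$ on $\R^w$, is $2l-1$ on the $l$-th plane of the first copy of $V$, and is $2l$ on the $l$-th plane of the second copy. The time-$2\pi$ map of $H_*$ is $\iota$. Let
$$
K=\tfrac12\langle p_V,T_{(0,1)}T_o\,q_V\rangle .
$$
Its flow rotates all these planes at speed $1/2$, and in time $\theta$ it takes $\ell_o$ to $\ell_{(\theta,0)}$. The functions $H_*$ and $K$ Poisson commute and are invariant under $N$ and $\iota$.

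For small irrational $\eps$, the ellipsoid $\{H_*+\eps K=1\}$ has the frequency $1/2$ with multiplicity $w$, and the simple frequencies $k\pm\eps/2$, $1\le k\le16$. These $33$ numbers are pairwise incommensurable. So the closed characteristics are $32$ circles together with the orbits in $T^*\R^w$. Each of the $32$ circles is reversed by $N$ and is therefore a brake orbit.

Identify $T^*S^{n-1}$ with $\{|q|=1,\ \langle q,p\rangle=0\}$. Let $P$ be the unit sphere of $\R^w\times V$, embedded in $S^{n-1}$ by $(y,v)\mapsto(y,v/\sqrt2,v/\sqrt2)$. Let $Z\subset T^*S^{n-1}$ be the zero section over $P$, and let $Z_0=Z\cap\{v=0\}$. For $\zeta\in B$ consider the great spheres
$$
E^+_\zeta=S^{n-1}\cap(\R^w\times\ell_\zeta\times\ell_\zeta),\qquad E^-_\zeta=E^+_\zeta\cap\{y=0\},
$$
and let $R^\pm_\zeta$ be their conormal bundles. In $T^*S^{n-1}$ we have ${\rm Fix}(N)=R^+_o$ and ${\rm Fix}(\iota N)=R^-_o$. Moreover
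\begin{equation}\label{e:disjoint}
(R^+_\zeta\cup R^-_\zeta)\cap(R^+_o\cup R^-_o)\subset Z_0\qquad\hbox{if }\zeta\ne o.
\end{equation}
Indeed, a common point has $q_V=p_V=0$. Hence $y\neq0$, so the point lies in $R_o^+$ and $p_y=0$.

We call $t$ a \textsf{real time} of a curve $z(\cdot)$ in $T^*S^{n-1}$ if either $t\in2\pi\Z$ and $z(t)\in R^+_o$, or $t\in\pi+2\pi\Z$ and $z(t)\in R^-_o$.

\begin{assumption}\label{ass:H}
$\cT$ is a fixed, sufficiently small open neighborhood of $Z$ in $T^*S^{n-1}$, invariant under $N$, $\iota$ and the flow of $K$. The number $\eps$ is irrational. The function $H\in C^2(\R/2\pi\Z\times\cT)$ equals $\eps K$ outside a compact set, and
$$
H(t,\iota z)=H(t,z)=H(-t,Nz).
$$
\end{assumption}

\begin{lemma}\label{lem:red}
Under Assumption~\ref{ass:H}, if $\eps$ and $\|H\|_{C^2}$ are small, then $H$ determines a hypersurface $\Sigma\in\mathcal H^c_b(2n)$. It tends to $\{H_*=1\}$ in $C^2$ as these two numbers tend to $0$. Its brake orbits are the $32$ circles above, and the solutions of the Hamiltonian system of $H$ that have at least two real times, taken modulo $(t,z)\mapsto(t+2\pi,\iota z)$.
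\end{lemma}

\begin{proof}[\bf Proof]
Parametrize the hypersurface $\{q\ne0,\ \langle q,p\rangle=0\}$ by $(\varrho q,p/\varrho)$, with $\varrho>0$ and $z=(q,p)\in T^*S^{n-1}$. The symplectic form restricts to the canonical form in $z$. Near $p=0$ this hypersurface is transverse to the flow of $H_*$, and we may use $I=H_*-1$ in place of $\varrho$. Flowing for time $t$ gives a symplectic immersion
\begin{equation}\label{e:tube}
T^*\R\times\cT\supset\{|I|\hbox{ small}\}\ni(t,I,z)\longmapsto\R^{2n},
\end{equation}
which is invariant under $(t,I,z)\mapsto(t+2\pi,I,\iota z)$.

There are no other identifications when $I=0$ and $z\in Z$. To see this, suppose that the flow takes one point $(q,0)$ with $q/|q|\in P$ to another in time $t$. If $v=0$, then $t/2\in\pi\Z$. If $v$ has a nonzero component in the $l$-th plane, then $(2l-1)t$ and $2lt$ lie in $\pi\Z$ and have equal cosines. In both cases $t\in2\pi\Z$. So for small $\cT$ the quotient of (\ref{e:tube}) is an embedded tube. It misses the $32$ circles, because on each of them only one copy of $T^*V$ is nonzero. It contains all the other brake orbits of the ellipsoid.

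In the tube, $K$ depends only on $z$, and $N$ acts as $(t,I,z)\mapsto(-t,I,Nz)$. Define $\Sigma$ by replacing the piece $\{I+\eps K=0\}$ of the ellipsoid with $\{I+H=0\}$. It is $N$-invariant and $C^2$-close to $\{H_*=1\}$, hence convex with positive curvature. Its characteristics in the tube are the curves $(t,-H(t,z(t)),z(t))$, where $z(\cdot)$ solves the Hamiltonian system of $H$. They never leave the tube, and they meet ${\rm Fix}(N)$ exactly at the real times.
\end{proof}

\noindent{2.3.\; \bf Slowing down an irrational rotation.}\;
Put
$$
A=\begin{pmatrix}1&2\\2&5\end{pmatrix},\qquad\mu=3+2\sqrt2,\qquad\alpha=1-\sqrt2 .
$$
Then $A\in{\rm SL}(2,\Z)$ is the identity modulo $2$, and
\begin{equation}\label{e:A}
A(1,\alpha)=\mu^{-1}(1,\alpha),\qquad A(0,1)=2(1,\alpha)+\mu(0,1).
\end{equation}
Let $M$ be a large even integer, $\eps=1/(M-\alpha)$ and $M_j=\mu^jM$. On the torus $\T=(\R/2\pi\Z)^2$ with points $u=(\theta,\varphi)$, put
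$$
\partial=\partial_\theta+\alpha\partial_\varphi,\qquad t(u)=M\theta-\varphi,\qquad\hbox{so that }\ \eps\,\partial t=1 .
$$
For objects attached to a parameter $s\in[j,j+1]$, the notation $f\lesssim g$ means
$$
f\le C(\log M_j)^C\,g\qquad\hbox{with $C$ independent of $M$, $j$ and $s$.}
$$
Norms of time-dependent objects include the derivatives in $t$.

\begin{proposition}\label{prop:slow}
There is a neighborhood $O$ of $o$ in $B$ with the following property. For every large even $M$ and every $s\ge0$ there are a smooth map $\Gamma_s:\T\to B$, a number $\omega(s)>0$, and smooth vector fields $X_s(t),Y_s(t)$ on $B$ depending smoothly on $t\in\R/2\pi\Z$. All of these are piecewise smooth in $s$, both $\Gamma_s$ and $\omega(s)$ are continuous in $s$, and:
\begin{enumerate}
\item[\rm (G1)] $\Gamma_0(\theta,\varphi)=(\theta,0)$, and for all $u\in\T$,
$$
\eps\,\partial\Gamma_s(u)=X_s(t(u),\Gamma_s(u)),\qquad\partial_s\Gamma_s(u)=Y_s(t(u),\Gamma_s(u));
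$$
\item[\rm (G2)] $X_s(-t)^*=-X_s(t)$ and $Y_s(-t)^*=Y_s(t)$;
\item[\rm (G3)] $\omega$ is nonincreasing, $\omega=\eps$ on $[0,1]$, $\omega(j+1)=\eps\mu^{-j}$, and on $O$, in the coordinates $(\theta,\nu)$,
$$
X_s=\omega(s)\,\partial_\theta,\qquad(\partial_t+\omega(s)\partial_\theta)Y_s=\omega'(s)\,\partial_\theta;
$$
\item[\rm (G4)] $\|Y_s\|_{C^3}+|\omega'/\omega|\lesssim1$ and $\|X_s\|_{C^3}+\|\partial_tY_s\|_{C^3}\lesssim M_j^{-1}$.
\end{enumerate}
\end{proposition}

\noindent{2.4.\; \bf Coordinates and Hamiltonians near $Z$.}\;
All choices in this subsection are equivariant under $r$ and $\iota$, and are independent of $M$. Let $x_\infty\in P$ be the point $y=0$, $(a,b)=(1,0)$, and let $x_0=-x_\infty$. Near $x_\infty$ we have the coordinates
$$
\xi=(\xi',y,{\rm Im}\,a),\qquad\xi'=\mathfrak h(v)\ \hbox{ written as }(\theta,\nu).
$$
In particular $\xi_1=\theta$. The transition map from stereographic coordinates to $\xi$ has a positive diagonal derivative at the origin. Its germ therefore extends to a compactly supported equivariant diffeomorphism. In this way we extend $\xi$ to a diffeomorphism $P\setminus\{x_0\}\to\R^{w+15}$ which is stereographic near $x_0$. Then $\eta=\xi/|\xi|^2$ is a smooth chart on $P\setminus\{x_\infty\}$ centered at $x_0$. The vector field $\mathsf E=\xi\cdot\partial_\xi=-\eta\cdot\partial_\eta$ is smooth on $P$.

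Choose a smooth map $\Pi:P\to{\rm SO}(V)$ such that $\Pi(x)\ell_o=\ell_{\mathfrak h(v)}$ for $x=(y,v)$ near $x_\infty$. One can take $\Pi=(1+T_\zeta T_o)/|\zeta+o|$, where $\zeta(x)$ is $\mathfrak h(v)$ cut off to $o$. Identify $P\times V$ with a neighborhood of $P$ in $S^{n-1}$ by sending $(x,e)$ to the unit vector in the direction
$$
\Bigl(y,\ \tfrac1{\sqrt2}\bigl(v+\Pi(x)e\bigr),\ \tfrac1{\sqrt2}\bigl(v-\Pi(x)e\bigr)\Bigr).
$$
For $x$ near $x_\infty$ we then have
\begin{equation}\label{e:straight}
E^+_\zeta=\{\xi'=\zeta,\ e\in\ell_o\},\qquad E^-_\zeta=E^+_\zeta\cap\{y=0\}.
\end{equation}
Fix a ball $U=\{|\xi|\le r_1\}$ such that (\ref{e:straight}) holds near $U$ and $\xi'\in O$ on $U$.

Write points of $T^*(P\times V)$ as $z=(x,p_x,e,p_e)$, so that $Z=\{p_x=0,\ e=p_e=0\}$. Over $U$, let $p'$ and $p_1$ be the momenta conjugate to $\xi'$ and $\xi_1$. Take a metric on $P$ that is Euclidean in $\xi$ on $U$, and put
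$$
W_\lambda=\{|p_x|^2+|e|^2+|p_e|^2\le\lambda^2r_2^2\}.
$$
Here $r_2$ is so small that $W_3\subset\cT\cap\{|p|\le1\}$. Fix smooth functions $\chi$ and $\vartheta_0$ of $|p_x|^2+|e|^2+|p_e|^2$, with $\chi=1$ on $W_{1/2}$ and $\vartheta_0=1$ on $W_1$, supported in the interiors of $W_1$ and $W_2$ respectively. Diffeomorphisms of $P$ act on $P\times V$ trivially in $e$. Let $D_k$ be the cotangent lift of the time-$k$ map of $\mathsf E$.

\begin{lemma}\label{lem:lift}
There is a linear map $Y\mapsto G_Y$ from smooth vector fields on $B$ to functions on $W_3$ such that:
\begin{enumerate}
\item[\rm (a)] if $\zeta$ moves with velocity $Y(\zeta)$, and $\mathsf w$ is a velocity field of the moving sphere $E^\pm_\zeta$, then $G_Y=\langle p,\mathsf w\rangle$ on $R^\pm_\zeta$;
\item[\rm (b)] $G_Y$ is smooth outside $Z_0$, $\|G_Y\|_{C^{1,1}}\le C\|Y\|_{C^2}$, and $\|G_Y\|_{C^3}\le C\|Y\|_{C^3}$ outside any fixed neighborhood of $Z_0$;
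\item[\rm (c)] $G_Y$ vanishes on $Z$ and is even in $(e,p_e)$, and $G_Y\circ\iota=G_Y$, $G_Y\circ N=-G_{Y^*}$;
\item[\rm (d)] $G_Y=\langle p',Y(\xi')\rangle$ over $U$.
\end{enumerate}
\end{lemma}

\begin{proof}[\bf Proof]
Since $Y(\zeta)\perp\zeta$, the operator $\Omega_Y(\zeta)=\frac12T_{Y(\zeta)}T_\zeta$ is skew and $[\Omega_Y(\zeta),T_\zeta]=T_{Y(\zeta)}$. So $q_V\mapsto\Omega_Y(\zeta)q_V$ is a velocity field of $E^\pm_\zeta$. Extend $\Omega_Y$ to $\R^9$ homogeneously of degree $0$, and multiply it by a radial function that vanishes near $0$ and equals $1$ for $|\zeta|\ge1/2$. Define $\hat\zeta\in\R^9$ by
$$
\langle\hat\zeta,\zeta\rangle=\frac{\langle T_\zeta q_V,q_V\rangle-\langle T_\zeta p_V,p_V\rangle}{|q_V|^2+|p|^2}\qquad\hbox{for all }\zeta\in\R^9,
$$
and put $G^0_Y=\langle p_V,\Omega_Y(\hat\zeta)q_V\rangle$. On $(R^\pm_\zeta\cap W_3)\setminus Z_0$ the vector $\hat\zeta$ is $\zeta$ times a number in $[1/2,1]$, so $G_Y^0$ satisfies (a). It is homogeneous of degree $2$ in $(q_V,p)$ and smooth for $(q_V,p)\ne0$, which gives (b). It satisfies (c), because $e\mapsto-e$ is the exchange of the two copies of $V$, and $r\Omega_Y(\zeta^*)r=\Omega_{Y^*}(\zeta)$.

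By (\ref{e:straight}), the function $\langle p',Y(\xi')\rangle$ satisfies (a)--(c) near $U$. Patch the two functions with an invariant cut-off function on $P$.
\end{proof}

We shall use (a) together with the following standard fact.

\begin{lemma}\label{lem:transport}
Let $E_s$ be a smooth family of properly embedded submanifolds, moving with the velocity field $\mathsf w_s$. Let $F_s$ be a $C^{1,1}$ Hamiltonian on an open subset of the cotangent bundle, equal to $\langle p,\mathsf w_s\rangle$ on the conormal bundle of $E_s$. Then a trajectory of $F_s$ lies in that conormal bundle either for all $s$ or for no $s$.
\end{lemma}

\begin{proof}[\bf Proof]
This holds for the Hamiltonian $\langle p,\mathsf w_s\rangle$. The difference $F_s-\langle p,\mathsf w_s\rangle$ vanishes on a Lagrangian submanifold, so its Hamiltonian vector field is tangent to that submanifold. Uniqueness for Lipschitz equations finishes the proof.
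\end{proof}

For $c>0$ define $\mathfrak m(x,p_x,e,p_e)=(x,c^2p_x,ce,cp_e)$. This map multiplies the symplectic form by $c^2$ and preserves every $R^\pm_\zeta$. Put $\rho_0=2\mu^2/r_1$.

\begin{lemma}\label{lem:contr}
There are $c\in(0,1/4)$ and $C>0$ with the following property. Let $\rho\in[\mu^{-2}\rho_0,\rho_0]$, $0\le k\le\log2$ and $m\ge2$. Then there is a radial diffeomorphism $\phi$ of $P$ with
$$
\phi(\eta)=\eta\ \hbox{ for }|\eta|\ge\rho,\qquad\phi(\eta)=ce^k\eta\ \hbox{ for }|\eta|\le\rho\mu^{-1/m},
$$
and a symplectic diffeomorphism $Q''$ commuting with $N$ and $\iota$, such that:
\begin{enumerate}
\item[\rm (a)] $Q''$ is compactly supported in ${\rm Int}(W_1)\cap\{|\eta|<\rho\}$, and $\|(Q'')^{\pm1}\|_{C^2}\le Cm^C$;
\item[\rm (b)] the set $D_k\mathfrak m(W_2)$ lies in $W_{1/4}$; on it $Q''=\hat\phi$, and its image lies in $W_{1/2}$.
\end{enumerate}
\end{lemma}

\section{Proof of Proposition~\ref{prop:slow}}\label{sec:slow}

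We first open the great circle into an immersed torus $\gamma$, and then deform $\gamma\circ A^{j-1}$ into $\gamma\circ A^j$ for each $j$. By (\ref{e:A}), each such deformation divides the speed by $\mu$. The torus cannot be embedded, since $u\mapsto-u$ has four fixed points and $\zeta\mapsto\zeta^*$ has only two. The next lemma serves to handle its double points. For $s\in[j,j+1]$ put $\delta=M_j^{-6}$.

\begin{lemma}\label{lem:div}
Let $m$ and $F$ be smooth functions on an open subset of $\R$ or $\R^2$, whose derivatives of order at most $4$ are $\lesssim|m|+\delta$ in absolute value. Then
$$
F=Lm+R,\qquad\hbox{where }\ L=\frac{Fm}{m^2+\delta^2},\quad R=\frac{F\delta^2}{m^2+\delta^2},
$$
and $\|L\|_{C^4}\lesssim1$, $\|R\|_{C^4}\lesssim\delta$.
\end{lemma}

\begin{proof}[\bf Proof]
The derivatives of $(m^2+\delta^2)^{-1}$ of order at most $4$ are $\lesssim(|m|+\delta)^{-2}$. Apply the Leibniz rule.
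\end{proof}

Call a fixed smooth function $m$ of one variable a \textsf{profile} if its zero set has finitely many boundary points, and near each of them $m=\pm e^{-1/d}$ on the side where $m\ne0$. Here $d$ is the distance to that point. On bounded intervals a profile satisfies, for each $k$,
\begin{equation}\label{e:profile}
|m^{(k)}|\lesssim|m|+\delta .
\end{equation}
Indeed $|m^{(k)}|\le Cd^{-2k}e^{-1/d}$. This is $\lesssim|m|$ if $1/d\le2\log(1/\delta)$, and is at most $C\delta$ otherwise.

\begin{proof}[\bf Proof of Proposition~\ref{prop:slow}]
All the maps $\Gamma_s$ below satisfy $\Gamma_s(-u)=\Gamma_s(u)^*$. Since $t(-u)=-t(u)$, we obtain (G2) at the end by averaging $X_s(t)$ with $-X_s(-t)^*$, and $Y_s(t)$ with $Y_s(-t)^*$. This preserves (G1), (G3) and (G4) if $O$ is symmetric. We shall shrink $O$ finitely many times.\\

{\bf Step 1} ({\it An immersed torus}). Take an even profile $\mathfrak n$ that equals $1$ on $[-1,1]$ and is nonzero exactly on $(-2,2)$. Take an odd profile $m$ with $|m|\le1$ that vanishes exactly on $[-\frac1{20},\frac1{20}]$ and equals $1$ on $[\frac1{10},\infty)$.

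Choose smooth functions $g_1,g_2,g_3$ on $\R/2\pi\Z$, with $g_1,g_2$ odd and $g_3$ even, as follows. The curve $(g_1,g_2)$ is an immersed figure eight which identifies only $0$ and $\pi$. For $\varphi_0\in\{0,\pi\}$ and small $\tau$,
$$
(g_1,g_2,g_3)(\varphi_0+\tau)=(\tau,\pm\tau,\pm1),\qquad\hbox{where }\pm1=\cos\varphi_0 .
$$
For $(g_1,g_2)$ one can modify $(\frac12\sin2\varphi,\sin\varphi)$ slightly.

For $\theta_0\in\{0,\pi\}$ put $\tau_1=\theta-\theta_0\in(-\pi,\pi]$, $\psi=\varphi-\alpha\tau_1$, and
$$
f^{\theta_0}(\theta,\varphi)=\mathfrak n(\tau_1)\bigl(g_1(\psi),\ g_2(\psi),\ m(\tau_1)g_3(\psi)\bigr).
$$
Note that $\partial\tau_1=1$ and $\partial\psi=0$. Let $f=(f^0,f^\pi,0)\in\R^7$ and $\gamma(u)=(\theta,f(u))$. Then $\gamma$ is an equivariant immersion.

Near each point $(\theta_0,\varphi_0)$ use the coordinates
$$
u=(\theta_0,\varphi_0)+\tau_1(1,\alpha)+\tau_2(0,1).
$$
While working near $\theta_0$, let $\nu_1,\nu_2,\nu_3$ denote the three coordinates that carry $f^{\theta_0}$. Fix a small $d\le1/160$. The part of $\gamma$ in the box
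$$
\mathcal B=\{|\theta-\theta_0|<1,\ |\nu_1|<3d,\ |\nu_2|<3d\}
$$
consists of the two sheets
\begin{equation}\label{e:sheets}
\theta-\theta_0=\tau_1,\qquad(\nu_1,\nu_2,\nu_3)=(\tau_2,\pm\tau_2,\pm m(\tau_1)),
\end{equation}
on which the other coordinates vanish. The only points that $\gamma$ identifies are the corresponding points of these two sheets with $\tau_2=0$ and $|\tau_1|\le\frac1{20}$.\\

{\bf Step 2} ({\it The interval $0\le s\le1$}). Put $\lambda=\log(1+1/\delta)$ and $a(s)=\delta(e^{\lambda s}-1)$. Then $a(0)=0$, $a(1)=1$, $a'=\lambda(a+\delta)$ and $\lambda\lesssim1$. Let $\Gamma_s=(\theta,a(s)f)$.

Each nonzero component of $f$ has the form $f_k=m_k(\tau_1)\tilde g_k(\psi)$ with a profile $m_k$. By (\ref{e:profile}) and Lemma~\ref{lem:div}, $m_k'=L_km_k+R_k$. Regard $f_k$ and $\psi$ as functions of $(t,\theta)$ by substituting $\varphi=M\theta-t$. Define
\begin{align*}
Y_s&=\lambda\sum_k(\nu_k+\delta f_k)\,\partial_{\nu_k},\\
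X_s&=\eps\Bigl(\partial_\theta+\sum_k\bigl(L_k\nu_k+a(s)R_k\tilde g_k(\psi)\bigr)\partial_{\nu_k}\Bigr),
\end{align*}
both cut off for large $|\nu|$. Then (G1) holds. The terms that depend on $t$ have $C^4$ norm $\lesssim\delta M^4$, which gives (G4). For $|\theta|<\frac1{20}$ all $m_k'$ vanish. There $X_s=\eps\partial_\theta$, and $f$ depends only on $\psi=\theta/\eps-t$. This gives (G3).\\

{\bf Step 3} ({\it The interval $j\le s\le j+\frac12$, $j\ge1$: lengthening the double segments}). At $s=j$ we have $\Gamma_s=\gamma\circ A^{j-1}$. We keep $\omega=\eps\mu^{1-j}$ in this step. By (\ref{e:A}), $A$ acts near each $(\theta_0,\varphi_0)$ by
$$
(\tau_1,\tau_2)\mapsto(\tau_1/\mu+2\tau_2,\ \mu\tau_2).
$$
Put $m^\sharp(\tau)=m(\tau_1/\mu+2\tau_2)$, and write $m$ for $m(\tau_1)$. Let $|\tau_2|\le2d$. If $m^\sharp\neq0$, then $|\tau_1|>\mu/40>\frac1{10}$, and $m={\rm sign}(m^\sharp)$. If $|\tau_1|\ge\frac34$, then $m^\sharp=m$.

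Take an even cut-off function $\beta$ that equals $1$ on $[-d,d]$ and is supported in $(-2d,2d)$. With the function $a(\cdot)$ of Step~2, formed with the present $\delta$, let $a=a(1-2(s-j))$ and
$$
m_s=m+(1-a)\,\beta(\tau_2)\,(m^\sharp-m).
$$
Let $\gamma_s$ be obtained from $\gamma$ by replacing $m$ with $m_s$ in (\ref{e:sheets}), and put $\Gamma_s=\gamma_s\circ A^{j-1}$. Then $\eps\,\partial\Gamma_s=\omega\,(\partial\gamma_s)\circ A^{j-1}$.

For $|\tau_2|<d$ we have $m_s=am+(1-a)m^\sharp$, and therefore $|m_s|\ge\max(a|m|,|m^\sharp|)$. Also $|\partial_sa|\lesssim a+\delta$. By (\ref{e:profile}), Lemma~\ref{lem:div} applies on this strip to $m_s$ and to either of the functions
$$
F=\partial_{\tau_1}m_s,\qquad F=\partial_sm_s .
$$
Write $F=Lm_s+R$ accordingly.

The sign $\pm$ of a sheet can be read off from the time. As a function of the argument $u$ of $\gamma_s$, the time is $t={\bf k}\cdot u$, where ${\bf k}=(M,-1)A^{1-j}$. This integer vector is congruent to $(0,1)$ modulo $2$, and $|{\bf k}|\le CM_j$. So on the two sheets
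$$
\pm1=\mathfrak s:=\cos\bigl(t-\tau_1\,{\bf k}\cdot(1,\alpha)-\tau_2\,{\bf k}\cdot(0,1)\bigr).
$$
Regard $\tau=(\theta-\theta_0,\nu_1)$ as a function on $\mathcal B$, and put
$$
\widehat F=\beta(2\nu_1)\,(L\nu_3+R\,\mathfrak s)+(1-\beta(2\nu_1))\,F\,\frac{\nu_2}{\nu_1}.
$$
Then $\widehat F=\pm F$ on the two sheets, and $\widehat F=0$ wherever $F=0$. Since $\|\mathfrak s\|_{C^4}\le CM_j^4$, on bounded sets we have $\|\widehat F\|_{C^3}\lesssim1$ and $\|\partial_t\widehat F\|_{C^3}\lesssim M_j^{-2}$.

Let $Y_s$ be $\widehat{\partial_sm_s}\,\partial_{\nu_3}$, cut off in $(\nu_2,\dots,\nu_7)$ away from the sheets and extended by zero outside the two boxes. In $\mathcal B$ the field $\partial_\theta+\widehat{\partial_{\tau_1}m_s}\,\partial_{\nu_3}$ extends $\partial\gamma_s$. Outside a fixed compact part of the two boxes, $\gamma_s=\gamma$ is an embedding, so there $\partial\gamma$ extends to a fixed smooth field. Patch these fields by a fixed partition of unity, and multiply by $\omega$ to get $X_s$. Now (G1) and (G4) hold. Near $o$ we have $m_s=0$, so $X_s=\omega\partial_\theta$ and $Y_s=0$, which is (G3).\\

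{\bf Step 4} ({\it The interval $j+\frac12\le s\le j+1$: applying $A$}). The map $\gamma^\sharp=\gamma_{j+1/2}$ does not depend on $j$ or $M$. Both $\gamma^\sharp$ and $\gamma\circ A$ are equivariant immersions. For both, the set of non-injectivity is the union $\Delta$ of the four segments $\{\tau_2=0,\ |\tau_1|\le\mu/20\}$.

Near $\Delta$ we have $\gamma\circ A=\Lambda\circ\gamma^\sharp$. Here $\Lambda$ is the linear map
$$
(\theta-\theta_0,\nu_1,\nu_2)\longmapsto\bigl((\theta-\theta_0)/\mu+2\nu_1,\ \mu\nu_1,\ \mu\nu_2\bigr)
$$
that fixes the other coordinates. The straight path from the identity to $\Lambda$ consists of invertible maps which take the two arcs $\gamma^\sharp(\Delta)$ into themselves. Cutting off its generator gives an equivariant isotopy of $B$. It carries $\gamma^\sharp$ to a map $\gamma^\flat$ that equals $\gamma\circ A$ near $\Delta$.

Let $B'$ be the complement in $B$ of the two arcs $\gamma^\flat(\Delta)$. It is homotopy equivalent to $S^7$. The involutions act freely on $\T\setminus\Delta$ and on $B'$, and both $\gamma^\flat$ and $\gamma\circ A$ are proper embeddings $\T\setminus\Delta\to B'$. Since $B'$ is $2$-connected, they are equivariantly homotopic relative to a neighborhood of $\Delta$. Pass to the quotients. A generic homotopy between embeddings of a surface in an $8$-manifold is an isotopy, because $2\cdot2+1<8$. Extend this isotopy to a compactly supported ambient one, and lift it to $B'$.

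The two isotopies together form an equivariant isotopy $h_s$ of $B$, which depends only on $s-j$ and carries $\gamma^\sharp$ to $\gamma\circ A$. Near $o$ it is linear, and $h_s\partial_\theta=\kappa_s\partial_\theta$ with $\kappa_s$ nonincreasing from $1$ to $1/\mu$. Put
$$
\Gamma_s=h_s\circ\Gamma_{j+1/2},\qquad X_s=(h_s)_*X_{j+1/2},\qquad\omega(s)=\kappa_s\,\eps\mu^{1-j},
$$
and let $Y_s$ be the generator of $h_s$. Then (G1), (G3) and (G4) hold, and $\Gamma_{j+1}=\gamma\circ A^j$.
\end{proof}

\section{Proofs of Theorem~\ref{th:main} and Corollary~\ref{cor:main}}\label{sec:main}

We work in the extended phase space $T^*\R\times T^*S^{n-1}$, with points $(t,I,z)$. Symplectic maps in $z$ act trivially on $(t,I)$, while $\mathfrak m$ multiplies $I$ by $c^2$. Put
$$
u^+(t)=\eps t\,(1,\alpha),\qquad u^-(t)=(0,\pi)+\eps(t-\pi)(1,\alpha),
$$
so that $t(u^\pm(t))=t$ modulo $2\pi$. Let $\cL^\pm_s$ be the conormal bundle of
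$$
\bigl\{(t,q)\in\R\times S^{n-1}\ \big|\ q\in E^\pm_{\Gamma_s(u^\pm(t))}\bigr\}.
$$
These Lagrangian submanifolds are $\mathfrak m$-invariant. By (G1) and Lemma~\ref{lem:lift}(a), over $W_3$,
\begin{equation}\label{e:inlevel}
\cL^\pm_s\subset\{I+G_{X_s(t)}=0\},\qquad\cL^\pm_0\subset\{I+\eps K=0\}.
\end{equation}
The second inclusion holds everywhere. Thus $\cL_0^\pm$ contain the characteristics of the ellipsoid in the tube that issue from ${\rm Fix}(N)$.

All maps constructed below preserve $t$, are $2\pi$-periodic in $t$, and commute with $\iota$ and with $(t,I,z)\mapsto(-t,I,Nz)$. The Hamiltonians $H_i$, $H_i^+$ and $H^{(i)}$ have the symmetries of Assumption~\ref{ass:H}. This follows each time from (G2) and Lemma~\ref{lem:lift}(c).

\begin{proof}[\bf Proof of Theorem~\ref{th:main}]
{\bf Step 1} ({\it Subdivision}). Let $\kappa\in(0,\log2)$ be a small constant, to be fixed in Step~2 independently of $M$. By (G4) we can divide each $[j,j+1]$ into $n_j$ equal parts, with $2\le n_j\lesssim1$, such that on each part
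\begin{equation}\label{e:small}
\int\bigl(\|Y_s\|_{C^3}+|\omega'/\omega|\bigr)\,ds\le\kappa .
\end{equation}
Let $0=s_0<s_1<\cdots$ be all the division points. Given $i$, the letter $j$ denotes the integer with $[s_i,s_{i+1}]\subset[j,j+1]$. Put
$$
\omega_i=\omega(s_i),\qquad H_i=G_{X_{s_i}(t)},\qquad k_i=\log\frac{\omega_i}{\omega_{i+1}},\qquad\rho_i=\rho_0\,\mu^{-s_i}\frac{\eps}{\omega_i}.
$$
We write $\cL_i$ for either of $\cL^\pm_{s_i}$. By (G3),
$$
\mu^{-2}\rho_0\le\rho_i\le\rho_0,\qquad\rho_{i+1}=e^{k_i}\mu^{-1/n_j}\rho_i .
$$
So the set $U_i=\{|\eta|\ge\rho_i\}=\{|\xi|\le1/\rho_i\}$ lies in $\{|\xi|\le r_1/2\}$. By (G3) and Lemma~\ref{lem:lift}(d),
\begin{equation}\label{e:transl}
H_i=\omega_ip_1\qquad\hbox{over }U.
\end{equation}

{\bf Step 2} ({\it Moving $\cL_i$}). For $s\in[s_i,s_{i+1}]$ put $k(s)=\log(\omega_i/\omega(s))\ge0$ and
$$
F_s(t,z)=\chi(z)\Bigl(k'(s)\langle p_x,\mathsf E\rangle+G_{Y_s(t)}\bigl(D_{k(s)}^{-1}z\bigr)\Bigr).
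$$
Let $Q'$ be its flow in the extended phase space from $s_i$ to $s_{i+1}$. It has the form
$$
Q'(t,I,z)=(t,\ I+g(t,z),\ Q'_t(z)),
$$
where $-g$ is the integral of $\partial_tF_s$ along the trajectory. It is supported over the interior of $W_1$.

The function $F_s$ vanishes on $Z$ and is even in $(e,p_e)$, so the flow preserves $Z$. By (\ref{e:small}) and Lemma~\ref{lem:lift}(b), the flow is uniformly bi-Lipschitz, is smooth outside $Z$, and moves points by $O(\kappa)$. In particular, trajectories that start or end outside a fixed neighborhood of $Z$ stay outside a smaller fixed one. The variational equations and (G4) then give, outside any fixed neighborhood of $Z$,
\begin{equation}\label{e:Qest}
\|(Q'_t)^{\pm1}\|_{C^2}\le C,\qquad\|g\|_{C^2}\lesssim M_j^{-1}.
\end{equation}

Fix $\kappa$ so small that trajectories ending over $W_{1/4}$ stay over the interior of $W_{1/2}$, and those ending over $U_i$ stay over the interior of $U$. Apply Lemma~\ref{lem:transport}, with (G1) and Lemma~\ref{lem:lift}(a), to the conormal bundles $D_{k(s)}\cL^\pm_s$. This gives
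\begin{equation}\label{e:moved}
Q'(\cL_i)=D_{k_i}(\cL_{i+1})\qquad\hbox{over }W_{1/4}.
\end{equation}

Over $U$ we have $F_s=\chi\,\langle p_x,\mathsf w\rangle$, where $\mathsf w=k'\xi+e^kY_s(t,e^{-k}\xi')$ and $\chi$ does not depend on $\xi$. Since $e^k=\omega_i/\omega$ and $k'=-\omega'/\omega$, property (G3) gives
$$
(\partial_t+\omega_i\partial_{\xi_1})\mathsf w=(k'\omega_i+e^k\omega')\,\partial_{\xi_1}=0 .
$$
So $F_s$ Poisson commutes with $I+\omega_ip_1$ over $U$. By (\ref{e:transl}),
\begin{equation}\label{e:commute}
(I+H_i)\circ(Q')^{-1}=I+H_i\qquad\hbox{over }U_i .
\end{equation}

{\bf Step 3} ({\it Contracting, and inserting $H_{i+1}$}). Apply Lemma~\ref{lem:contr} with $(\rho,k,m)=(\rho_i,k_i,n_j)$, and put
$$
Q_i=Q''\circ Q',\qquad S_i=\hat\phi\circ D_{k_i}\circ\mathfrak m .
$$
The map $S_i$ multiplies the symplectic form by $c^2$. It preserves $Z$ and takes $W_2$ into $W_{1/2}$. In the canonical coordinates $(\eta,p_\eta,e,p_e)$,
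\begin{equation}\label{e:similar}
S_i(z)=cz\qquad\hbox{for }|\eta|\le\rho_{i+1},
\end{equation}
and the image of this region lies over $\{|\eta|<\rho_i\}$. By (\ref{e:moved}), Lemma~\ref{lem:contr}(b) and the $\mathfrak m$-invariance of $\cL_{i+1}$,
\begin{equation}\label{e:match}
Q_i(\cL_i)=S_i(\cL_{i+1})\qquad\hbox{over }S_i(W_2).
\end{equation}

Define $\widetilde H_i$ on $\R\times W_1$ by $I+\widetilde H_i=(I+H_i)\circ Q_i^{-1}$. With $\vartheta=\vartheta_0\circ S_i^{-1}$, put
$$
H_i^+=\vartheta\cdot c^2H_{i+1}\circ S_i^{-1}+(1-\vartheta)\,\widetilde H_i .
$$
This function equals $H_i$ near $\partial W_1$ and is smooth outside $S_i(Z_0)$. We claim that over $W_1$,
\begin{align}
&Q_i(\cL_i)\subset\{I+H_i^+=0\},\label{e:P1}\\
&H_i^+=H_i\quad\hbox{over }U_i,\label{e:P2}\\
&\|H_i^+\|_{C^{1,1}}\lesssim M_j^{-1}.\label{e:P3}
\end{align}

By (\ref{e:inlevel}) and (\ref{e:match}), both functions being interpolated equal $-I$ on $Q_i(\cL_i)$ wherever they are used. This proves (\ref{e:P1}).

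Over $U_i$, both $Q''$ and $\hat\phi$ are the identity. There $\widetilde H_i=H_i=\omega_ip_1$ by (\ref{e:commute}), while $c^2H_{i+1}\circ S_i^{-1}=e^{k_i}\omega_{i+1}p_1=\omega_ip_1$. This proves (\ref{e:P2}).

For (\ref{e:P3}), note that the $C^{1,1}$ norms of $H_i$ and $H_{i+1}$ are $\lesssim M_j^{-1}$, by (G4) and Lemma~\ref{lem:lift}(b). Since $n_j\lesssim1$, the $C^2$ norm of $(Q'')^{-1}$ is $\lesssim1$. The same holds for $S_i^{-1}=\mathfrak m^{-1}D_{k_i}^{-1}(Q'')^{-1}$ on $S_i(W_2)$. This bounds $\vartheta$ and the first term. Where $\vartheta\ne1$, the point $(Q'')^{-1}z$ lies outside $D_{k_i}\mathfrak m(W_1)$, and that set contains a neighborhood of $Z$ independent of $i$ and $M$. So (\ref{e:Qest}) bounds the second term, in which $\widetilde H_i=(H_i-g)\circ Q_i^{-1}$.\\

{\bf Step 4} ({\it Iteration and passage to the limit}). Start with $\Psi_0=\Theta_0={\rm id}$ and $H^{(0)}=\vartheta_0H_0+(1-\vartheta_0)\eps K$ on $\cT$. Define
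$$
\Psi_{i+1}=\Psi_i\circ S_i,\qquad\Theta_{i+1}=(\Psi_i\circ Q_i\circ\Psi_i^{-1})\circ\Theta_i,
$$
$$
H^{(i+1)}=c^{2i}H_i^+\circ\Psi_i^{-1}\ \hbox{ on }\Psi_i(W_1),\qquad H^{(i+1)}=H^{(i)}\ \hbox{ elsewhere.}
$$
Each $\Theta_i$ is a homeomorphism supported over $W_1$. It preserves $Z$, and outside $Z$ it is a symplectic diffeomorphism. From (\ref{e:inlevel}), (\ref{e:match}) and (\ref{e:P1}) we obtain by induction:
\begin{enumerate}
\item[(I1)] $H^{(i)}=c^{2i}H_i\circ\Psi_i^{-1}$ on $\Psi_i(W_1)$, and $H^{(i)}$ is smooth outside $\Psi_i(Z_0)$;
\item[(I2)] $\Theta_i(\cL_0)\subset\{I+H^{(i)}=0\}$ over $\cT$, and $\Theta_i(\cL_0)=\Psi_i(\cL_i)$ over $\Psi_i(W_1)$.
\end{enumerate}

Put $\cN_i=\Psi_i(W_1\cap\{|\eta|\le\rho_i\})$. By (\ref{e:similar}), $\Psi_i(z)=c^iz$ on $W_1\cap\{|\eta|\le\rho_i\}$. So the $\cN_i$ are nested compact neighborhoods that shrink to the point $x_0\in Z$. Since $Z_0$ does not lie over $U$, we have $\Psi_i(Z_0)\subset\cN_i$. By (\ref{e:P2}) and (I1), $H^{(i+1)}=H^{(i)}$ outside $\cN_i$. Therefore
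$$
H:=H^{(i)}\quad\hbox{outside }\cN_i\qquad(i=0,1,\dots)
$$
defines a smooth function on $\R/2\pi\Z\times(\cT\setminus\{x_0\})$.

On $\cN_i\setminus\cN_{i+1}$ we have $H(t,z)=c^{2i}H_i^+(t,c^{-i}z)$. By (\ref{e:P3}), all derivatives of $H$ of order at most $2$ are bounded there by $C(\log M_j)^C/M_j$. This bound tends to $0$ as $i\to\infty$. So $H$ extends to a $C^2$ function whose $2$-jet vanishes along $z=x_0$. The same bound, together with the formula for $H^{(0)}$, shows that $\|H\|_{C^2}\to0$ as $M\to\infty$. For large $M$, Lemma~\ref{lem:red} now gives $\Sigma\in\mathcal H^c_b(2n)$, as $C^2$-close to $\{H_*=1\}$ as we wish.\\

{\bf Step 5} ({\it The solutions in $Z$}). The constant curve $x_0$ is a solution, and every $t\in\pi\Z$ is a real time for it. It gives one brake orbit. The hypersurface $\Sigma$ is smooth outside this orbit. Since the $2$-jet of $H$ vanishes along it, its linearized Poincar\'e map is $d\iota$, an involution.

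The set $Z\setminus\cN_i$ is the image under $\Psi_i$ of the ball $\{|\xi|<1/\rho_i\}$. On it consider
$$
\Xi=\omega_i^{-1}\,\xi\circ\Psi_i^{-1}.
$$
Over $U_i$ the map $S_i^{-1}$ multiplies $\xi$ by $\omega_{i+1}/\omega_i$, so these formulas agree for different $i$. Since $\rho_i\omega_i\to0$, they define a diffeomorphism $\Xi:Z\setminus\{x_0\}\to\R^{w+15}$.

By (I1) and (\ref{e:transl}), the Hamiltonian vector field of $H$ is tangent to $Z\setminus\{x_0\}$ and equals $\partial/\partial\Xi_1$ there. Hence $Z$ is a union of complete solutions, and by uniqueness no other solution meets it. Both $N$ and $\iota N$ change the sign of $\Xi_1$, so $\Xi_1=0$ at a real time. Thus a solution in $Z\setminus\{x_0\}$ has at most one real time.\\

{\bf Step 6} ({\it The solutions outside $Z$}). Suppose that a solution $z(\cdot)$ outside $Z$ has real times $t_0<t_1$. We may assume that $t_0=0$ or $t_0=\pi$. Let $\cL=\cL^+_0$ in the first case and $\cL=\cL^-_0$ in the second. For large $i$ the compact set $z([t_0,t_1])$ misses $\cN_i$. Then
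$$
\tilde z(t)=\bigl(t,-H^{(i)}(t,z(t)),z(t)\bigr),\qquad t_0\le t\le t_1,
$$
is a characteristic of $\{I+H^{(i)}=0\}$.

At times in $\pi\Z$ the map $\Theta_i$ commutes with $N$ and $\iota$, so it preserves $R^+_o$ and $R^-_o$. The slice of $\cL$ at time $t_0$ projects onto the one of these two sets prescribed by the real time $t_0$. By (I2), $\tilde z(t_0)\in\Theta_i(\cL)$.

Outside $Z$, the set $\Theta_i(\cL)$ is a smooth, relatively closed Lagrangian submanifold contained in $\{I+H^{(i)}=0\}$. It is therefore a union of characteristics, and so $\tilde z(t_1)\in\Theta_i(\cL)$. Consequently the $z$-component of $\Theta_i^{-1}(\tilde z(t_1))$ lies in
$$
(R^+_\zeta\cup R^-_\zeta)\cap(R^+_o\cup R^-_o),\qquad\zeta=\bigl(\eps(t_1-t_0),\,0\bigr).
$$
Since $\eps$ is irrational and $t_1-t_0\in\pi\Z\setminus\{0\}$, we have $\zeta\ne o$. By (\ref{e:disjoint}) this point lies in $Z$. Hence $z(t_1)\in Z$, a contradiction.

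By Lemma~\ref{lem:red}, the brake orbits of $\Sigma$ are exactly the $32$ circles and the orbit of Step~5.
\end{proof}

Corollary~\ref{cor:main} follows at once from Theorem~\ref{th:main}(I).

\appendix

\section{Proof of Lemma~\ref{lem:contr}}\label{app:contr}

Take a nondecreasing smooth function $\beta$ that equals $0$ on $(-\infty,\frac12]$ and $1$ on $[1,\infty)$. Let $\varrho(s)$ solve
$$
\dot\varrho=-d\,\varrho,\qquad d=\rho-\varrho,\qquad\varrho(0)=\rho\mu^{-1/m},
$$
and stop at the time $s_*$ at which $\varrho(s_*)=ce^k\varrho(0)$. We have $d(0)\ge(Cm)^{-1}$ and $\dot d=d\varrho\ge c\varrho(0)\,d$. Hence $s_*\le C\log m$, with $C$ depending on $c$.

Let $\phi_s$ be the flow of
$$
\mathsf w_s(\eta)=-b_s(\rho-|\eta|)\,\eta,\qquad b_s(\sigma)=d(s)\,\beta(\sigma/d(s)),
$$
and put $\phi=\phi_{s_*}$. On $\{|\eta|\le\varrho(s)\}$ this field is $-d\,\eta$, and it vanishes for $|\eta|\ge\rho-d/2$. So $\phi$ has the required form. Let $Q''$ be the time-$s_*$ map of the Hamiltonian $\chi\,\langle p_\eta,\mathsf w_s\rangle$. It commutes with $N$ and $\iota$, and has the support stated in (a).

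{\it Proof of} (b). The matrix $D\mathsf w_s$ is symmetric, and its eigenvalues are at least $-d$ because $b_s'\ge0$. Hence
$$
\|(D\phi_s)^{-1}\|\le\exp\int_0^sd=\frac{\varrho(0)}{\varrho(s)}\le\frac1c .
$$
On $D_k\mathfrak m(W_2)$ we have $|p_x|\le C_0c^2$ and $|e|+|p_e|\le C_0c$. So on the image of this set under $\hat\phi_s$ we have $|p_x|+|e|+|p_e|\le C_1c$. Here $C_0$ and $C_1$ do not depend on $c$, $m$ or $s$. Fix $c$ so small that all these images lie in $W_{1/4}$. There $\chi=1$, and (b) follows.

{\it Proof of the estimate in} (a). Put $\sigma=\rho-|\eta|$. Both $b_s(\sigma)/\sigma$ and $b_s'(\sigma)$ are fixed functions of $\log\sigma-\log d(s)$, with bounded derivatives of all orders. In Hamilton's equations, $\dot\eta$ is $b_s$ times a smooth function. Near $|\eta|=\rho$ the other components are combinations of $b_s$ and $b_s'$ with smooth coefficients.

Use the coordinates $(\log\sigma,\ \eta/|\eta|,\ p_\eta,\ e,\ p_e)$ near $|\eta|=\rho$, and the original coordinates elsewhere. In them the Hamiltonian vector field has uniformly bounded $C^2$ norm. By Gronwall's inequality, the derivatives of $(Q'')^{\pm1}$ of order $1$ and $2$ in these coordinates are at most $Ce^{Cs_*}\le Cm^C$. On the support of the flow we have $\sigma\ge d(0)/2\ge(Cm)^{-1}$. So returning to the original coordinates costs only another power of $m$. \hfill$\Box$

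\end{document}
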